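\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amsthm,amssymb,enumerate}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\xx}{\mathbf{x}}
\newcommand{\Br}{\operatorname{Br}}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title[The fundamental group of the space of curves]{The Fundamental Group of the Space of Smooth Curves in a Toric Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

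\begin{document}

\begin{abstract}
In 1981, Dolgachev and Libgober asked for the fundamental group of the space of smooth members of a linear system. We give an explicit presentation of this group for every ample complete linear system on every smooth projective toric surface. More generally, for any lattice polygon $\Delta$ we present the fundamental group of the space of nondegenerate polynomials with Newton polygon $\Delta$, that is, of the complement of the principal $A$-determinant. The moduli space of Harnack curves serves as the base point. The generators are the loops around its facets and the loops that turn the coefficients of a patchworking polynomial. All relations come from lattice polygons with at most five lattice points.
\end{abstract}
\maketitle

\section{Introduction}

The smooth curves of a linear system $|L|$ on a complex surface form the complement of the discriminant $\cD\subset |L|$. The group $\pi_1(|L|\setminus\cD)$ plays for these curves the role that the braid group plays for points on a line. Dolgachev and Libgober \cite{DL} proposed to compute it, and did so for some systems of elliptic curves. L\"onne \cite{Lo} found a presentation for hypersurfaces in projective space. On Hirzebruch surfaces, certain trigonal systems were treated by Bolognesi and L\"onne \cite{BL} and certain hyperelliptic systems by Salter \cite{Sa2}. For general smooth toric surfaces, the work of Cr\'etois and Lang \cite{CL} and of Salter \cite{Sa1} describes the image of the group in the mapping class group, but not the group itself.

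The question has a version for any lattice polygon $\Delta$. Let $A=\Delta\cap\ZZ^2$ and let $U_\Delta\subset\CC^A$ be the set of polynomials with Newton polygon $\Delta$ whose curve is smooth and transversal to the toric boundary. This is the complement of the principal $A$-determinant \cite{GKZ}, so $\pi_1(U_\Delta)$ is the group represented by the monodromy of $A$-hypergeometric functions. Forsg{\aa}rd and Matusevich \cite{FM} proved a surjectivity theorem for such groups, and pointed out the lack of general results that compute them.

We compute both groups with the help of Harnack curves. Extending work of Kenyon and Okounkov \cite{KO}, Olarte \cite{Ol} showed that their moduli space is the product of an affine space and an orthant. This provides a contractible real chamber $H\subset U_\Delta$, and two kinds of loops based in it. For each $v\in A$ that is not a vertex of $\Delta$ there is a loop $\sigma_v$ around the corresponding facet of $H$. For each regular unimodular triangulation $T$ and each $\lambda\in\ZZ^A$ there is a loop $X_T^\lambda$, which starts at a Harnack curve patchworked along $T$ and turns its $w$-th coefficient $\lambda(w)$ times. Loops of these two kinds were used in \cite{CL} to produce mapping classes.

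\begin{maintheorem}\label{thm1}
Let $\Delta$ be any lattice polygon. The loops $\sigma_v$ and $X_T^\lambda$ generate $\pi_1(U_\Delta)$, and the relations {\rm (R0)--(R4)} of Definition \ref{def:group} are a complete set of relations.
\end{maintheorem}

Apart from the lattice relations among the $X_T^\lambda$, the list consists of three product formulas, commutation relations, and braid relations of length three and four. It is indexed by cones of codimension at most two in the secondary fan, much as mapping class groups are presented by means of a two-dimensional complex in \cite{HT}. Although there can be exponentially many triangulations, most of them can be discarded. Theorem \ref{thm:small} gives a presentation of the same form in which the number of generators and relations is polynomial in $|A|$.

The problem of Dolgachev and Libgober for toric surfaces then has the following answer.

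\begin{maintheorem}\label{thm2}
Let $L$ be an ample line bundle with polygon $\Delta$ on a smooth projective toric surface. A presentation of $\pi_1(|L|\setminus\cD)$ is obtained from that of Theorem \ref{thm1} by adding the relations
\begin{itemize}
\item $X_T^{(1,\dots,1)}=1$;
\item $\sigma_v=1$ for $v\in\partial\Delta$;
\item $X_T^{\delta_w}=1$ whenever a vertex $w$ of $\Delta$ lies in only one triangle of $T$, where $\delta_w$ is the indicator function of $w$.
\end{itemize}
\end{maintheorem}

Section 2 collects the background, and section 3 defines the abstract group. In section 4 we prove Theorem \ref{thm1} locally, near each cone of codimension at most two in the fan of convex functions on $A$. This comes down to a computation for each of the three polygons with four lattice points and the six polygons with five. In section 5 we construct maps
\[
\pi_1\begin{Bmatrix}\text{Generic plane}\\ \text{section of }U_\Delta\end{Bmatrix}
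\longrightarrow
\pi_1\begin{Bmatrix}\text{Union of the}\\ \text{local pieces}\end{Bmatrix}
\longrightarrow
\begin{Bmatrix}\text{Abstract}\\ \text{group}\end{Bmatrix}
\longrightarrow \pi_1(U_\Delta)
\]
whose composition is an isomorphism by Zariski's theorem. The first map is the key step. On a generic plane at most two coefficients can be small at once. If we push the plane towards a unimodular triangulation, it therefore sees only the subdivisions obtained by raising two heights, and these are covered by the local computations. Section 6 lists some open questions.

Several ingredients have precedents. Diemer, Katzarkov and Kerr \cite{DKK} degenerate lines to chains of circuits and attach to each circuit a relation in a symplectic mapping class group. Our product formulas are counterparts of their relations in $\pi_1(U_\Delta)$. Kite \cite{Ki} studies paths near the toric boundary together with Lefschetz and Zariski--van Kampen arguments, in order to construct actions on derived categories. Our treatment of double components is a regeneration in the sense of Moishezon and Teicher \cite{MT}.

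\section{Preliminaries}

\subsection{Notation}
Throughout, $\Delta\subset\RR^2$ is a two-dimensional convex lattice polygon and $A=\Delta\cap\ZZ^2$. We call the vertices of $\Delta$ its \emph{corners}. Elements of $\CC^A$ are Laurent polynomials $f=\sum a_w\xx^w$, where $\xx^w=x^{w_1}y^{w_2}$. The standard basis of $\ZZ^A$ is $(\delta_w)_{w\in A}$. We set $m_v=3$ if $v$ is in the interior of $\Delta$ and $m_v=4$ if $v\in\partial\Delta$.

Loops are composed from left to right, and meridians of hypersurfaces are positively oriented. We write $\Br_m(a,b)$ for the relation $aba\cdots=bab\cdots$ with $m$ letters on each side.

\subsection{Subdivisions}
Let $\cC\subset\RR^A$ be the cone of restrictions of convex functions. Each $h\in\cC$ induces a regular subdivision $S(h)$ of $\Delta$, and by a \emph{subdivision} we always mean one of this form. These are the full subdivisions of \cite{Ol}. The closed cones $C_S=\overline{\{h\in\cC\mid S(h)=S\}}$ form a fan with support $\cC$. The linear span $L_S$ of $C_S$ consists of the functions that are affine on the lattice points of each cell.

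The \emph{level} of $S$ is the codimension of $C_S$. The subdivisions of level zero are the regular unimodular triangulations, which we just call \emph{triangulations}. Those of level one are called \emph{walls}. A point of $A$ is \emph{hidden} by $S$ if it is not a vertex of $S$. An edge is \emph{long} if its lattice length is at least two. A \emph{circuit} of $S$ is one of the following configurations:
\begin{itemize}
\item a \emph{flip}: a cell which is a parallelogram with four lattice points;
\item \emph{type I}: a triangular cell $pqr$ whose only other lattice point is an interior point $v$;
\item \emph{type II}: an edge $pq\subset\partial\Delta$ of length two with midpoint $v$, whose cell is a triangle $pqr$ of height one;
\item \emph{type III}: an edge $pq$ of length two with midpoint $v$, shared by two triangular cells $pqr$ and $pqs$ of height one.
\end{itemize}

\begin{table}[h]
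\[
\begin{array}{c|l|c}
\text{case}& g &\text{hidden points}\\ \hline
1& x+x^{-1}+xy+\beta y & v\\
2& x+x^{-1}+y+\beta y^{-1} & v\\
3& x+y+(xy)^{-1}+\beta xy & v\\
4& x^{-1}+\beta x-x^2+y & u,v\\
5& x+x^{-1}+\beta y-y^2 & u,v\\
6& y+(xy)^{-1}+\beta x-x^2 & u,v
\end{array}
\]
\caption{The polygons with five lattice points, given as Newton polygons. The point $v$ is the origin and $u$ is the exponent with coefficient $\beta$.}\label{tab:cells}
\end{table}

\begin{lemma}\label{lem:levels}
Apart from unimodular triangles, a wall consists of one circuit. Apart from unimodular triangles, a subdivision of level two consists either of two circuits, or of a cell from Table \ref{tab:cells} together with a triangle of height one across its long edge, if it has such an edge not contained in $\partial\Delta$.
\end{lemma}
\begin{proof}
The level is the dimension of the space spanned by the affine dependencies supported on cells, and a cell with $k$ lattice points has $k-3$ independent ones. Up to lattice equivalence there are three polygons with four lattice points, namely the cells in the list of circuits. Adding one more point gives the six classical polygons of Table \ref{tab:cells}. If $S$ has level two and contains one of these, then the dependencies of any other cell are supported on a common edge, which gives the stated form.

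It remains to see that any two or three circuits have linearly independent dependencies. Otherwise each point in the support of one of them lies in the support of another. A hidden point belongs to only one circuit, so all of them are flips. Two parallelograms share at most an edge, so we would have three parallelograms glued cyclically along opposite edges. This is impossible in the plane.
\end{proof}

\subsection{Nondegenerate polynomials}
A polynomial $f\in\CC^A$ is \emph{nondegenerate} if for every face $F$ of $\Delta$, including $\Delta$ and its corners, the truncation $f|_F$ has no singular zero in $(\CC^*)^2$. These polynomials form the set $U_\Delta$, and we write $\nabla=\CC^A\setminus U_\Delta$.

\begin{proposition}[{\cite[Chapter 10, Section 1]{GKZ}, see also \cite{SV}}]\label{prop:gkz}
The set $\nabla$ is the zero locus of a homogeneous polynomial $E_\Delta$. It is the product of a monomial in the corner coefficients, the discriminants of the long edges of $\Delta$, and the discriminant of $\Delta$ (which is $1$ if singular polynomials do not form a hypersurface). If $S(h)$ has cells $\Delta_i$, the terms of $E_\Delta$ of lowest $h$-weight add up to a nonzero multiple of $\prod_i E_{\Delta_i}(f|_{\Delta_i})$.
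\end{proposition}

\subsection{Harnack curves}
A real curve with Newton polygon $\Delta$ is \emph{Harnack} if it maps at most two-to-one to its amoeba \cite{Mi,MR}. The components of the complement of the amoeba are labelled by distinct points of $A$. The component labelled $w$ exists, in particular, if $|a_w\xx^w|$ somewhere exceeds the sum of the moduli of the other terms.

Let $\varepsilon_w=(-1)^{w_1w_2}$. If $h$ lies in the cone of a triangulation, far from its boundary, then the patchworking polynomial
\[
f_h=\sum_{w\in A}\varepsilon_we^{-h(w)}\xx^w
\]
is nondegenerate and defines a Harnack curve \cite[Appendix]{Mi}. For a flip with diagonals $pq$ and $rs$, the product in Proposition \ref{prop:gkz} is a monomial times $a_pa_q-a_ra_s$, and $\varepsilon_p\varepsilon_q=-\varepsilon_r\varepsilon_s$. So $h$ can cross flips without $f_h$ meeting $\nabla$, and all these patchworking polynomials lie in one connected component $H$ of $U_\Delta\cap\RR^A$.

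We will often \emph{centre} $f$ at a point $v\in A$. This means replacing it by $\pm\xx^{-v}f(\pm x,\pm y)$, with the signs chosen so that $\varepsilon$ becomes $(-1)^{(w_1+1)(w_2+1)}$. The new pattern is negative on $2\ZZ^2$ and positive elsewhere, so it is invariant under $\mathrm{GL}_2(\ZZ)$. It is the pattern used in Table \ref{tab:cells}.

\begin{proposition}[{\cite[Theorem 1 and Section 4]{Ol}}]\label{prop:olarte}
If $\Delta$ has $n$ corners, the moduli space of Harnack curves with Newton polygon $\Delta$ is homeomorphic to $\RR^{n-3}\times\RR_{\ge0}^{|A|-n}$. The nonnegative coordinates are indexed by the points $v\in A$ other than the corners. They are the areas of the holes of the amoeba and the distances between consecutive parallel tentacles.
\end{proposition}

This moduli space is the quotient of the set of Harnack polynomials by a free action of $(\RR^*)^3$. Hence $H$ is contractible, and we use it as a base point. For each $v$ that is not a corner, $H$ has a connected open facet $H_v$, on which the component labelled $v$ is the only one missing. A curve in $H_v$ has a single node or a single simple tangency with the toric boundary, so $\nabla$ is smooth along $H_v$.

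\begin{definition}
The element $\sigma_v\in\pi_1(U_\Delta,H)$ is the meridian of $\nabla$ at a point of $H_v$, reached from inside $H$. For a triangulation $T$ and $\lambda\in\ZZ^A$, the element $X_T^\lambda$ is the loop $a_w\mapsto e^{2\pi i\theta\lambda(w)}a_w$, $\theta\in[0,1]$, starting at $f_h$ with $h$ far inside $C_T$.
\end{definition}

\subsection{The theorems of Zariski and van Kampen}
We need two classical results, see \cite{HL} and \cite[Chapter 4]{Di}. The first is stated for affine cones. It follows from the projective version, in which the inclusion is $2$-connected, by passing to $\CC^*$-bundles.

\begin{proposition}\label{prop:zariski}
For a Zariski generic three-dimensional subspace $P\subset\CC^A$, the map $\pi_1(P\setminus\nabla)\to\pi_1(U_\Delta)$ is an isomorphism.
\end{proposition}

For the second, let $D'$ be a closed disc or annulus with coordinate $\beta$ and let $\Gamma$ be one of its boundary circles. Let $D$ be a closed disc with coordinate $c$. Let $Z\subset D'\times D$ be an analytic curve that misses $D'\times\partial D$ and is unbranched over $\partial D'$. We call the points of $Z$ over a given $\beta$ \emph{punctures}, and we speak of a \emph{collision} where two of them merge.

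\begin{proposition}\label{prop:vk}
Suppose that each collision has the local form $(c-c_0(\beta))^2=(\beta-\beta_0)^m\cdot\text{unit}$. Join the collisions to $\Gamma$ by paths in $D'$ that do not cross. Then $\pi_1((D'\times D)\setminus Z)$ is the quotient of the fundamental group of
\[
W=\big((\Gamma\times D)\cup(D'\times\partial D)\big)\setminus Z
\]
by one relation $\Br_m(a,b)$ for each collision, where $a$ and $b$ are the meridians of the two merging punctures, transported along the path.
\end{proposition}

We will meet nodes ($m=2$), cusps ($m=3$) and tangencies ($m=4$). Collisions over the same $\beta$ at distant values of $c$ can be separated by an isotopy, so they may be given separate paths. Our paths will follow the real axis, going round earlier collisions on small half-circles. When two real punctures cross at a node, their meridians commute, and consequently each puncture keeps its meridian after the crossing.

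\section{The presentation}

When the triangulation $T$ is understood, we abbreviate
\[
\sigma_v[\lambda]=X_T^{\lambda}\,\sigma_v\,X_T^{-\lambda}.
\]
The \emph{star} of $v$ consists of $v$ and its neighbours in $T$.

\begin{definition}\label{def:group}
Let $\Sigma$ be a set of subdivisions of level at most two which is closed under refinement. The group $G(\Sigma)$ has generators $X_T^\lambda$, for triangulations $T\in\Sigma$ and $\lambda\in\ZZ^A$, and $\sigma_v$, for the points $v$ hidden by some member of $\Sigma$. Each member of $\Sigma$ contributes the following relations.
\begin{enumerate}[(R1)]
\item[(R0)] For a triangulation $T$: $X_T^\lambda X_T^\mu=X_T^{\lambda+\mu}$.
\item[(R1)] For a flip wall, refined by $T$ and $T'$: $X_T^\lambda=X_{T'}^\lambda$ whenever $\lambda$ is affine on the parallelogram.
\item[(R2)] For a wall that hides $v$, refined by $T$: $\sigma_v[\lambda]=\sigma_v$ whenever $\lambda$ is affine on the star of $v$, and
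\[
X_T^{\delta_v}=
\begin{cases}
\sigma_v\,\sigma_v[\delta_p]\,\sigma_v[2\delta_p]&\text{in type I},\\
\sigma_v\,\sigma_v[\delta_p]&\text{in type II},\\
\sigma_v\,\sigma_v[\delta_r]\,\sigma_v[\delta_p]\,\sigma_v[\delta_p+\delta_r]&\text{in type III}.
\end{cases}
\]
In type III, moreover, $\Br_4(\sigma_v,X_T^{\delta_r})$.
\item[(R3)] For a subdivision of level two with a cell of case 1 or 3:
\[
\Br_{m_v}\big(\sigma_v,\;X_T^{\delta_v}X_{T'}^{-\delta_v}\big),
\]
whenever $T$ and $T'$ refine it and $T'$ arises from $T$ by flipping an edge at $v$.
\item[(R4)] For a subdivision of level two that hides two points $u$ and $v$, with $T$ the unique triangulation refining it:
\begin{enumerate}[(a)]
\item if $uv$ is not an edge of $T$, then $\sigma_u$ commutes with every $\sigma_v[\lambda]$;
\item if $uv$ is an edge in $\partial\Delta$, then $\Br_3(\sigma_u,\sigma_v)$;
\item if $uv$ is any other edge and $uvr$ is a triangle of $T$, then $\sigma_u\sigma_v=\sigma_v\sigma_u$ and $\Br_m(\sigma_u[\delta_r],\sigma_v)$ with $m=\max(m_u,m_v)$.
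\end{enumerate}
\end{enumerate}
The relations are imposed for all possible labellings of the points. We write $G_\Delta$ for this group when $\Sigma$ contains all subdivisions of level at most two, and $G_S$ when $\Sigma$ consists of $S$ and its refinements.
\end{definition}

Theorem \ref{thm1} says that $G_\Delta\cong\pi_1(U_\Delta)$. The presentation is finite in effect. In (R0)--(R2) one can restrict to lattice bases, and we will see that in (R4a) it is enough for the factors of the product formula for $u$ to commute with those for $v$.

\begin{example}
The triangle with corners $(0,0)$, $(d,0)$, $(0,1)$ has only one triangulation. Relation (R2) gives $\sigma_iX^{\delta_{i-1}}\sigma_i=X^{\delta_{i-1}+\delta_i}$, and (R4) gives the braid relations. Up to a factor $\ZZ^2$, this is the Bernstein presentation of the braid group of $d$ points in $\CC^*$, see \cite{vdL}.
\end{example}

The next lemma eliminates generators.

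\begin{lemma}\label{lem:elim}
Suppose that $T'$ arises from $T$ by flipping an edge $vw$, and that $T'$ refines a wall hiding $v$. The relations of these two walls imply that every $X_{T'}^\lambda$ is a word in $\sigma_v$ and the $X_T^\mu$.
\end{lemma}
\begin{proof}
The point $w$ is not in the star of $v$ in $T'$. So adding a multiple of $\delta_w$ to $\lambda$ does not change $X_{T'}^\lambda\sigma_vX_{T'}^{-\lambda}$, and in this way we can make $\lambda$ affine on the parallelogram. By (R1) all these conjugates are words of the required kind, and by (R2) so is $X_{T'}^{\delta_v}$. Finally, $\ZZ^A$ is generated by $\delta_v$ and the functions affine on the parallelogram.
\end{proof}

\section{Local models}

\subsection{Boxes}
Let $S$ have level $k\le 2$. We choose a set $I\subset A$ of $k$ \emph{free points}. It consists of the hidden points, of the point $u$ in cases 1--3, and, for each flip, of one of its vertices that lies in no cell of another circuit. Such a vertex exists: two parallelograms share at most two vertices, and the cells of a circuit hiding $v$ have at most four vertices in all, whose convex hull contains $v$. In every case $\RR^A=L_S\oplus\RR^I$.

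\begin{definition}
A \emph{box of type $S$} is a set of the form
\[
\BB=\Big\{\sum_w\varepsilon_we^{-h(w)}b_w\xx^w \;\Big|\; h\in K,\ b_w\in D_w \text{ for } w\in I,\ |b_w|=1\text{ otherwise}\Big\}.
\]
Here $K\subset C_S$ is convex, and $D_w$ is the disc $|b|\le\rho_w$ if $w$ is hidden and the annulus $\rho_w^{-1}\le|b|\le\rho_w$ otherwise. The \emph{depth} of $\BB$ is the distance from $K$ to the relative boundary of $C_S$. We put $\BB^\circ=\BB\setminus\nabla$, and we call a point \emph{positive} if all $b_w>0$.
\end{definition}

We always assume that the radii are large, that $\rho_v$ is large compared with $\rho_u$ in cases 1--6, and that the depth is large compared with the radii. The symbol $o(1)$ refers to the depth tending to infinity. By Proposition \ref{prop:gkz}, in this limit a rescaling of $E_\Delta$ converges uniformly in $b$ to the product of the $E_{\Delta_i}$ over the cells of $S$. Hence $\nabla$ converges, with multiplicities, to the divisor of this product, which we call the \emph{limit divisor}.

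This section is devoted to the following local form of Theorem \ref{thm1}.

\begin{proposition}\label{prop:local}
Let $\BB$ be a box of type $S$.
\begin{enumerate}[\rm(a)]
\item The positive part of $\BB^\circ$ has a contractible component $H_\BB\subset H$ which contains the positive points of all boxes of level zero inside $\BB$. It has one connected facet in $H_v$ for each hidden point $v$. Thus the generators of $G_S$ define loops in $\BB^\circ$ based in $H_\BB$.
\item These loops induce an isomorphism $G_S\cong\pi_1(\BB^\circ,H_\BB)$.
\end{enumerate}
\end{proposition}

For level zero the limit divisor is empty, so $\BB^\circ=K\times(S^1)^A$ and there is nothing to prove. In general, the positive points of $\BB$ lying at a given large depth or more in a cone $C_T$ form a convex set in logarithmic coordinates. So the containment in (a) only has to be checked at one point for each $T$.

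\subsection{Long edges}
A long edge between two cells contributes its discriminant twice to the limit divisor. We need to know how this double component splits.

Let $v$ be hidden in a long edge. Centre $f$ at $v$ and make the edge horizontal, in such a way that the cell below it, if there is one, is a triangle with apex $s=(j,-1)$. Rescale $f$, $x$ and $y$ by positive numbers so that $h$ vanishes on the upper cell. With $c=b_v$ we have
\begin{equation}\label{eq:edge}
f=g_+(x,y)-c+\eta\,x^jy^{-1}(1+o(1)).
\end{equation}
Here $g_+$ collects the nonconstant terms of nonnegative degree in $y$, and $g_+-c$ tends to the polynomial of the upper cell. The number $\eta$ is the coefficient of $s$. It tends to $0$ and has the same argument as $b_s$. By convexity, every other coefficient in the row $y^{-i}$ is $o(|\eta|^i)$. So \eqref{eq:edge} is uniform for $x$ in a compact subset of $\CC^*$ and $y$ bounded with $|y|\ge|\eta|$. If the edge lies in $\partial\Delta$, the last term is absent.

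Let $x_0$ be a critical point of $g_+(x,0)$ that stays nondegenerate in the limit. Let $c_0$ be its value and $\alpha=\partial_yg_+(x_0,0)$. For an edge in $\partial\Delta$, the equation $c=c_0$ defines a sheet of $\nabla$. For an interior edge, suppose that $\alpha$ stays away from $0$. Substituting $y=\sqrt\eta\,t$ in \eqref{eq:edge}, we find two critical points, which give the two disjoint sheets
\begin{equation}\label{eq:twins}
c=c_0\pm2\sqrt{\alpha\eta x_0^j}\,(1+o(1)).
\end{equation}
We call them \emph{twins}. They account for the multiplicity two of the limit divisor.

\subsection{Walls}
All three product formulas come from one model.

\begin{lemma}\label{lem:model}
Let $\chi$ be a primitive character of a compact torus $\TT$, let $D$ be a disc of radius $\rho>1$, and let
\[
Y=\{(\theta,b)\in\TT\times D\mid b^k\ne\chi(\theta)\},
\]
based at $(1,\rho)$. Write $X^\lambda$ for the elements of $\pi_1(\TT\times\partial D)$, $\delta$ for the class of $\partial D$, and $\ell(\lambda)$ for the winding number of $z=\chi/b^k$. Let $\sigma$ be the meridian of $b=1$ reached along the real axis, and let $\ell(\mu)=1$.

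Then $\pi_1(Y\setminus\{b=0\})$ is generated by the lattice and $\sigma$, subject to $\sigma[\lambda]=\sigma$ for $\lambda\in\ker\ell$. Killing the meridian of $\{b=0\}$ adds the relation
\[
X^\delta=\sigma\,\sigma[\mu]\cdots\sigma[(k-1)\mu].
\]
\end{lemma}
\begin{proof}
The function $z$ makes $Y\setminus\{b=0\}$ a trivial bundle over the set $\{|z|\ge\rho^{-k},\,z\neq1\}$. Its fibre is a torus with fundamental group $\ker\ell$, which gives the first claim. Follow $\partial D$ through the angle $2\pi j/k$ and then go radially to the puncture. Along the arc $z$ winds $-j$ times, so the resulting meridian is $\sigma[-j\mu]$. Modulo the meridian of $b=0$, the circle $\partial D$ is therefore $\sigma[-(k-1)\mu]\cdots\sigma[-\mu]\,\sigma$. Now conjugate by $X^{(k-1)\mu}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local} for walls]
For a flip, the limit divisor is $b_rb_s/b_pb_q=-1$. It is smooth and reduced, so $\nabla$ is isotopic to it. An annulus punctured at $-1$ retracts onto its two boundary circles joined by the positive segment. This gives two lattices amalgamated as in (R1), and $H_\BB$ is the whole positive part.

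In types I and II, the limit divisors are $b_v^3=27b_pb_qb_r$ and $b_v^2=4b_pb_q$. They are again smooth and reduced, and Lemma \ref{lem:model} with $\mu=\delta_p$ gives (R2).

In type III, the limit divisor is that of type II taken twice. Remove a thin tube around it. The rest has the presentation of type II, with the meridian $e$ of the tube in place of $\sigma_v$ and with $\ell(\lambda)=\lambda(p)+\lambda(q)-2\lambda(v)$. Up to the factor $K$, the tube is a disc bundle over a torus with fundamental group $\ker\ell$. Take $p=(1,0)$, $r=(0,1)$ and $s=(j,-1)$, and use the fibre coordinate $\zeta=c/c_0-1$. Since $c_0=2b_px_0(1+o(1))$, equation \eqref{eq:twins} says that $\zeta^2$ is a small positive multiple of
\[
b_rb_sb_v^{j-2}b_p^{-j}\,(1+o(1)).
\]
This character has winding number $1$ on $\delta_r$, and its kernel in $\ker\ell$ consists of the functions affine on the star. So Lemma \ref{lem:model} applies to the tube, with $k=2$. It says that $\sigma_v$ commutes with these functions and with $eX^{2\delta_r}$, and that $e=\sigma_v\sigma_v[\delta_r]$.

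Glue the two pieces by van Kampen's theorem and eliminate $e$. The relation $X^{\delta_v}=e\,e[\delta_p]$ becomes the product formula. The commutation of $e$ with $X^{\delta_r}$, and that of $\sigma_v$ with $eX^{2\delta_r}=(\sigma_vX^{\delta_r})^2$, both become $\Br_4(\sigma_v,X^{\delta_r})$. This is (R2).

In types I--III we let $H_\BB$ be the set of positive points where $b_v$ exceeds the largest real puncture. On its facet, each monomial other than that of $v$ still dominates somewhere, so the facet lies in $H_v$.
\end{proof}

We record two consequences of the proof. The factors in the product formula generate the fundamental group of the punctured disc $D_v$. In type III, the twin of the puncture on $H_v$ is real, and its meridian is $\sigma_v[\pm\delta_r]$, according to the side on which we pass the first puncture.

\subsection{Two circuits}
\begin{proof}[Proof of Proposition \ref{prop:local} for two circuits]
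Let $I=\{u,v\}$. The factor of the limit divisor that belongs to either circuit involves only its own free coordinate. So in each fibre $D_u\times D_v$ the curve $\nabla$ is a grid. It consists of disjoint, nearly horizontal sheets and disjoint, nearly vertical sheets, where for type III we use \eqref{eq:twins}. Its complement is a product of two punctured discs or annuli, with fundamental groups $F_u$ and $F_v$, and (a) follows from the case of walls. Moreover,
\[
\pi_1(\BB^\circ)=(F_u\times F_v)\rtimes\ZZ^{A\setminus I}.
\]
This is the amalgam of the groups of two walls over the lattice of a triangulation $T$, modulo $[F_u,F_v]=1$. We compare it with $G_S$.

If both points are hidden, then $[F_u,F_v]=1$ is (R4a).

Suppose that only $v$ is hidden, and let $T'$ be the flip of $T$. Then $F_u$ is generated by $X_T^{\delta_u}$ and $X_{T'}^{\delta_u}$, and $u$ is not in the star of $v$. As in Lemma \ref{lem:elim}, each $\sigma_v[\lambda]$ can be written with $\lambda$ affine on the parallelogram. It then commutes with both generators by (R0)--(R2).

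If there are two flips, then by (R1) each of the two generators of $F_u$ lies in a common lattice with each of the two generators of $F_v$, so they commute. The lattice of the fourth triangulation is generated by the sublattices that it shares with its two neighbours.

In each case we get a surjection $\pi_1(\BB^\circ)\to G_S$. All relations of $G_S$ hold in $\pi_1(\BB^\circ)$, those of walls because $\BB$ contains boxes of these types. The resulting map $G_S\to\pi_1(\BB^\circ)$ is a left inverse of the surjection, so both are isomorphisms.
\end{proof}

\subsection{Cells with five lattice points}
Let $S$ have a cell from Table \ref{tab:cells}. Centre $f$ at $v$ and put $\beta=b_u$, $c=b_v$. We regard $\BB$ as a family of copies of $D_u\times D_v$ over $K\times(S^1)^{A\setminus I}$. The fibres where the remaining $b_w$ equal $1$ are called \emph{real}.

By rotating $f$, $x$ and $y$ we can make the other three coefficients of the cell equal to those of $g$. So in every fibre the limit divisor is a rotated copy of one curve $Z$. It consists of the pairs $(\beta,c)$ such that $c$ is a critical value of $g$, or of the restriction of $g$ to its long edge. This curve is listed in Table \ref{tab:curves}.

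\begin{table}[h]
\[
\begin{array}{c|l|l|c}
& Z &\text{collisions}&N\\ \hline
1& c=\pm2,\ \ c=-\beta-\beta^{-1} & \text{tangencies at }\beta=\pm1&2\\
2& c=\pm2\pm2\sqrt\beta & \text{a node at }\beta=1&1\\
3& (t^{-4}-t^{-1},\ t+2t^{-2}) & \text{cusps at }t^3=4&3\\
4& (2t+t^{-2},\ t^2+2t^{-1}) & \text{cusps at }t^3=1&3\\
5& c=\pm2,\ \ c=\beta^2/4\pm2 & \text{nodes at }\beta^4=4^4,&4\\
 & & \text{two tangencies at }\beta=0&\\
6& (2t^2+t^{-3},\ t^4+3t^{-1}) & \text{nodes at }\beta^5=5^5,&5\\
 & & \text{cusps at }t^5=3/4&
\end{array}
\]
\caption{The limit curves in the $(\beta,c)$-plane.}\label{tab:curves}
\end{table}

In cases 3, 4 and 6 the critical points satisfy $x=y=t$, $x=t$ and $(x,y)=(t^2,t^{-1})$, respectively. A node would correspond to two double roots of
\[
\beta t^4+2t^3-ct^2+1,\qquad t^3-\beta t^2+ct-1,\qquad t^5-\beta t^3+ct-2.
\]
The first polynomial is never a square and the second is a cubic. Comparing coefficients, the third has two double roots exactly when it equals $(t^2+\omega t-\omega^2)^2(t-2\omega)$ with $\omega^5=1$, and then $\beta=5\omega^2$.

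The rotations of $(f,x,y)$ that fix the three normalized coefficients act on $\beta$ through the $N$-th roots of unity, with $N$ as in the table. They permute the collisions of each kind transitively. Each of them is the monodromy of a loop in $(S^1)^{A\setminus I}$.

\begin{lemma}\label{lem:regen}
The collisions of $\nabla$ in a fibre are obtained from those of $Z$ as follows.
\begin{enumerate}[\rm(i)]
\item A collision that does not involve an interior long edge persists.
\item A node involving an interior long edge becomes two nodes.
\item A tangency involving an interior long edge becomes three cusps. In a real fibre, when a real puncture approaches the twins at $c=2$ from above, it meets the larger twin at one of these cusps.
\item In case 4 with an interior long edge, a cusp becomes three nodes and two cusps. In a real fibre, as $\beta$ decreases towards the cusp at $3$, there are four real punctures $c_v'<c_v<c_u<c_u'$. First $c_v$ and $c_u$ cross at a node. Then $c_v$ meets $c_u'$ at a cusp, and $c_u$ meets $c_v'$ at a cusp.
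\end{enumerate}
Turning $\eta$ exchanges the two nodes in {\rm(ii)}. It rotates cyclically the three cusps in {\rm(iii)} and the three nodes in {\rm(iv)}.
\end{lemma}
\begin{proof}
The punctures are critical values of holomorphic functions close to $g$ or to its restriction to the edge. Since $\nabla$ converges with multiplicities, the punctures found below are all that there are. A node is a transversal crossing of the values at two nondegenerate critical points. A cusp is a critical point of type $A_2$, unfolded versally by $\beta$ and $c$. Both are stable under perturbation. Together with \eqref{eq:twins} this proves (ii), and (i) except for tangencies.

By symmetry it is enough to consider the tangency at $c=2$. It occurs at $(x,y)=(1,0)$, with $\beta_0=-1$ in case 1 and $\beta_0=0$ in case 5. Near this point we can solve $\partial_xg_+=0$ for $x$. This turns $g_+$ into
\[
c_0+\alpha y-\gamma y^2+O(y^3).
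\]
Here $\alpha$ is a local coordinate on $D_u$ close to $\beta-\beta_0$, and $\gamma$ is close to $1/4$ in case 1 and to $1$ in case 5. For an edge in $\partial\Delta$, the two punctures are $c_0$ and $c_0+\alpha^2\cdot\text{unit}$, which completes (i).

For an interior edge, add the last term of \eqref{eq:edge} and put $y=\eta^{1/3}t$ and $\alpha=\eta^{1/3}a$. After subtracting $c_0$ and dividing by $\eta^{2/3}$, the function tends to
\[
at-\gamma t^2+t^{-1}.
\]
Its level sets are given by cubic equations, so there are no nodes, and there are three cusps at $\gamma t^3=1$. For large $|a|$ the three rescaled punctures are asymptotic to $\pm2\sqrt a$ and $a^2/4\gamma$, so there are no further collisions near $\beta_0$. For large $a>0$, the last two values $2\sqrt a$ and $a^2/4\gamma$ belong to the two positive critical points, and these merge as $a$ decreases. This proves (iii).

For (iv), solve $\partial_yf=0$ in \eqref{eq:edge}. This gives two functions
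\[
g_+(x,0)\pm2\sqrt{\eta x^j}\,(1+o(1)).
\]
Let $(x_*,\beta_*)$, close to $(1,3)$, be the degenerate critical point of $g_+(x,0)$. Put $x=x_*+\eta^{1/6}t$ and $\beta=\beta_*+\eta^{1/3}a$. After subtracting $g_+(x_*,0)$ and dividing by $\eta^{1/2}$, the two functions tend to $at-t^3\pm2$. Their critical values are
\[
\pm2(a/3)^{3/2}\pm2.
\]
These have nodes at $a^3=27$ and two cusps at $a=0$, and along the positive axis they collide in the stated order. For large $|a|$ the two pairs of twins are far apart compared with their width, so there are no further collisions.

The last assertion follows from \eqref{eq:twins} and from the factor $\eta^{1/3}$ in the two rescalings.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:local} in cases 1--6]
Let $\Gamma$ be the circle $|\beta|=\rho_u^{-1}$ in cases 1--3 and the circle $|\beta|=\rho_u$ in cases 4--6. Let $\mathbf W\subset\BB^\circ$ be the union over all fibres of the sets $W$ of Proposition \ref{prop:vk}.

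By Lemma \ref{lem:regen} the curves in the fibres form an equisingular family. So $\BB^\circ$ and $\mathbf W$ are fibre bundles over $K\times(S^1)^{A\setminus I}$, with a common section. Thus $\pi_1(\BB^\circ)$ is the quotient of $\pi_1(\mathbf W)$ by the relations of the collisions in one real fibre. Paths that differ by monodromy give conjugate relations. Below we follow a single real ray in $D_u$. Its images under the rotations, and under turning $\eta$, reach all the remaining collisions without crossing. So the relations found along this ray suffice.

\emph{The group $\pi_1(\mathbf W)$.} Over $\Gamma$, an inner disc of $D_v$ sweeps out a box for a wall hiding $v$. In case 2 it contains all the punctures. In cases 1 and 3 the remaining annulus has one puncture, near $-1/\beta$. It belongs to the flip of the edge $uv$, from the triangulation $T$ in which $v$ is joined to all points of the cell to a triangulation $T'$. So $\pi_1(\mathbf W)$ is the amalgam of the groups of these two walls over the lattice of $T'$.

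In cases 4--6 the remaining annulus crosses the wall hiding $u$, near $c=\beta^2/4$. It is homotopy equivalent to a box of that wall with $\nabla$ and $\{b_u=0\}$ removed, and attaching $D_u\times\partial D_v$ kills the meridian of $\{b_u=0\}$. So $\pi_1(\mathbf W)$ is the amalgam of the groups of the walls hiding $u$ and $v$ over the lattice of $T$.

In a real fibre over the positive point of $\Gamma$, let $c_v$ denote the puncture on $H_v$. In cases 4--6 let $c_u$ denote the puncture on $H_u$.

\emph{Cases 1--3.} The puncture $c_v$ takes part in no collision for $\beta>0$, so it remains the largest real puncture. The set $\{\beta>0,\ c>c_v\}$ is the component $H_\BB$ required in (a).

In cases 1 and 3, the element $\varphi=X_T^{\delta_v}X_{T'}^{-\delta_v}$ is the boundary of the outer annulus slit along the positive axis. So it is the meridian of the puncture near $-1/\beta$, reached through the upper half-plane. Move $\beta$ along half of $\Gamma$, so that this puncture travels through the upper half-plane to the positive axis. It is now the real neighbour of $c_v$, and the two meridians are $\varphi$ and $\sigma_v$. Let $\beta$ decrease along the negative axis. In case 3 these punctures come from the two positive critical points $t$, and they meet at a cusp. In case 1 they meet at a tangency if $v\in\partial\Delta$, and at a cusp otherwise, by Lemma \ref{lem:regen}. The relation is $\Br_{m_v}(\sigma_v,\varphi)$, which is (R3). In case 1 there is a second flip. Its relation (R3) holds by the same argument on the other boundary circle of $D_u$, and its new generators are redundant in $G_S$ by Lemma \ref{lem:elim}.

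In case 2 take $p=(1,0)$ and $r=(0,1)$. As $\beta$ increases to $1$, the punctures $2-2\sqrt\beta$ and $-2+2\sqrt\beta$ meet at a node. Turning $b_r$, respectively $b_p$, once clockwise carries them to $c_v$ through the upper half-plane. So their meridians are $\sigma_v[-\delta_r]$ and $\sigma_v[-\delta_p]$. After conjugation by $X_T^{\delta_p+\delta_r}$, the relation says that $\sigma_v[\delta_p]$ and $\sigma_v[\delta_r]$ commute. This already holds in $G_S$, as one sees by comparing the product formulas of the two walls of type III that refine $S$.

\emph{Cases 4--6.} Let $\beta$ decrease along the positive axis. The intervals $c_v<c<c_u$, up to the first collision, sweep out the component $H_\BB$ required in (a). In case 4 with the long edge in $\partial\Delta$, the two ends of the interval meet at the cusp near $\beta=3$. This gives (R4b).

In all the other situations, the wall hiding $u$ has type III and its long edge ends at $v$. So $c_u$ is followed by its twin $c_u'>c_u$, with meridian $\sigma_u[\pm\delta_r]$. We claim that $c_v$ first crosses $c_u$ at a node and then meets $c_u'$.
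\begin{itemize}
\item In case 4 this is Lemma \ref{lem:regen}(iv).
\item In case 5 the three punctures are close to $2$, $\beta^2/4-2$ and $\beta^2/4+2$. The node is near $\beta=4$. The second collision, near $\beta=0$, is a tangency if $v\in\partial\Delta$ and a cusp otherwise.
\item In case 6 there are three real critical points $t_1<0<t_2<t_3$, with values $c_u$, $c_v$, $c_u'$ in this order. The points $t_2$ and $t_3$ merge at the cusp $t=(3/4)^{1/5}$, where $\beta<5$. The node at $\beta=5$ involves the roots of $t^2+t-1$. The positive root is smaller than $(3/4)^{1/5}$, so these are $t_1$ and $t_2$.
\end{itemize}
We obtain $\sigma_u\sigma_v=\sigma_v\sigma_u$ and $\Br_{m_v}(\sigma_u[\pm\delta_r],\sigma_v)$. The sign does not matter, because $\sigma_u[-\delta_r]=\sigma_u\,\sigma_u[\delta_r]\,\sigma_u^{-1}$ by (R2). Conjugating by $X_T^{\delta_r}$ then shows that the relation is symmetric in $u$ and $v$, so the second cusp in case 4 adds nothing. The choice of $r$ does not matter either, since $\delta_r-\delta_s$ is affine on the star of $u$. Hence the relations are exactly (R4c).

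In all six cases, the relations of $G_S$ hold in $\pi_1(\BB^\circ)$. Conversely, we have presented $\pi_1(\BB^\circ)$ by a set of generators of $G_S$ and relations that hold in $G_S$. This proves (b).
\end{proof}

\section{From boxes to $U_\Delta$}

Let $\Sigma$ be as in Definition \ref{def:group}. Every relation of $G(\Sigma)$ holds in some box, so there is a homomorphism $\Phi:G(\Sigma)\to\pi_1(U_\Delta,H)$ sending each generator to the loop of the same name. We now construct an inverse.

\subsection{Gluing the boxes}
For $f$ with Newton polygon $\Delta$, let $\kappa(f)$ be the largest element of $\cC$ lying below the function $w\mapsto-\log|a_w|$. The map $\kappa$ is continuous. If the coefficients of $f$ are multiplied by factors with moduli in $[e^{-R},e^R]$, then each coordinate of $\kappa(f)$ changes by at most $R$.

Choose constants
\[
1=r_0\ll d_0\ll r_1\ll d_1\ll r_2\ll d_2,
\]
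each large in terms of the previous ones. For $S$ of level $k\le2$, let $C_S'$ be the set of points of $C_S$ at distance at least $d_k$ from its relative boundary. Let $O_S$ be the open $r_k$-neighbourhood of $C_S'$ in $\cC$. The sets $O_S$ are convex, and they cover all points of $\cC$ at distance more than $d_0+d_1+d_2$ from the cones of level at least three.

If $O_S$ meets $O_{S'}$ and $S'$ has level at most $k$, then some point of $C_S'$ is within $O(r_k)$ of the face $C_S\cap C_{S'}$. This face must then be $C_S$, which means that $S'$ refines $S$. Put
\[
\cN=U_\Delta\cap\bigcup_{S\in\Sigma}\kappa^{-1}(O_S).
\]

\begin{lemma}\label{lem:glue}
Take as base point of $\cN$ a positive point of $\kappa^{-1}(O_T)$, for a triangulation $T\in\Sigma$. There is a homomorphism $\Psi:\pi_1(\cN)\to G(\Sigma)$ such that $\Phi\circ\Psi$ is induced by the inclusion $\cN\subset U_\Delta$. It sends a loop $X_{T'}^\lambda$ or $\sigma_v$, joined to the base point through the sets $H_\BB$ of boxes of level at most one, to the generator of the same name.
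\end{lemma}
\begin{proof}
Suppose that $\kappa(f)$ is within $2r_k$ of $C_S'$. Then every vertex $w$ of $S$ is a vertex of $S(\kappa(f))$, so $-\log|a_w|=\kappa(f)(w)$. At hidden points we have $-\log|a_w|\ge\kappa(f)(w)$. Projecting $\kappa(f)$ to $L_S$ along $\RR^I$, we see that all such $f$ lie in one box $\BB_S$ of type $S$. Its radii depend only on $r_k$, and its depth is at least $d_k-O(r_k)$.

Let $S'$ be a proper refinement of $S$. Let $\BB_{S',S}$ be the part of $\BB_{S'}$ that lies over the projection of $O_S\cap O_{S'}$ to $L_{S'}$. If nonempty, it is a box of type $S'$ containing $\kappa^{-1}(O_S\cap O_{S'})$. It is contained in $\BB_S$, because $r_k$ is large compared with the radii of $\BB_{S'}$.

By Proposition \ref{prop:local}, the map $G_S\to G(\Sigma)$ defines a principal $G(\Sigma)$-covering of $\BB_S^\circ$, with a section over $H_{\BB_S}$. The inclusions of $\BB_{S',S}$ in $\BB_S$ and $\BB_{S'}$ respect the base sets, and they send generators to generators of the same name. So the two coverings are isomorphic over the connected set $\BB_{S',S}^\circ$, by a unique isomorphism that matches the sections.

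A nonempty triple intersection of the sets $\kappa^{-1}(O_S)$ is a box of level zero. It is connected and the three sections agree at its positive points, so the isomorphisms satisfy the cocycle condition. The coverings therefore glue over $\cN$, and we let $\Psi$ be the holonomy.

After extending the structure group by $\Phi$, each local covering is identified with the restriction of the universal covering of $U_\Delta$, compatibly with a fixed section over $H$. These identifications are also unique, so they glue. This proves the claim about $\Phi\circ\Psi$.
\end{proof}

\subsection{Raising two heights}
Call $h\in\cC$ \emph{generic} if it lies in none of the proper subspaces of the form $L_S+\RR^J$, where $J\subset A$ has at most two elements. For such $h$ let
\[
Q_h=\cC\cap\bigcup_{u,v\in A}\big(h+\RR_{\ge0}\delta_u+\RR_{\ge0}\delta_v\big),
\qquad
\Sigma_h=\{S(h')\mid h'\in Q_h\}.
\]
We call the sets $\cC\cap(h+\RR_{\ge0}\delta_w)$ the \emph{rays} of $h$. By genericity, the quadrants meet only cones of level at most two, the rays meet only cones of level at most one, and all these intersections are transversal. In particular, $\Sigma_h$ is closed under refinement. On the quadrant of $u$ and $v$, only these two points can be hidden. If $w$ is not a corner, its ray ends on a wall hiding $w$.

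\begin{lemma}\label{lem:rays}
The group $G(\Sigma_h)$ is generated by the $\sigma_v$ and the lattices of the triangulations met by the rays of $h$.
\end{lemma}
\begin{proof}
Fix a quadrant, and a generic linear function on it with positive coefficients. Order the triangulations met by the quadrant according to the minimum of this function on their closed regions. Let $T$ be one of them that is not met by a ray. Its minimum is attained in the open quadrant, on a cone $C_S$ of level two. We show that the lattice of $T$ is generated by the $\sigma_v$ and earlier lattices.

The segment from this point towards $h$ lies in $\cC$, so some earlier triangulation also refines $S$. Hence $S$ does not hide two points. If it hides none, it consists of two flips. The two neighbours of $T$ are then earlier, and (R1) suffices.

Suppose that $S$ hides one point $v$, and lower the height of $v$ slightly. If $S$ had a flip, we would remain in $C_T$, contradicting minimality. So we are in one of cases 1--3, and we enter the triangulation in which $v$ is joined to all points of the cell. That triangulation is earlier than $T$, and Lemma \ref{lem:elim} applies.
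\end{proof}

\begin{theorem}\label{thm:small}
For generic $h$, the map $\Phi:G(\Sigma_h)\to\pi_1(U_\Delta)$ is an isomorphism. The size of $\Sigma_h$ is bounded by a polynomial in $|A|$.
\end{theorem}
\begin{proof}
The bound holds because each of the quadrants is cut by $O(|A|^4)$ lines, one for each affine dependency of at most four points.

Choose a three-dimensional subspace $P_0\subset\CC^A$ with all Pl\"ucker coordinates nonzero. There is a constant $R$ such that, on the shell $\frac12\le\|b\|\le2$ in $P_0$, all but at most two coordinates have modulus at least $e^{-R}$. For large $\tau$, let $P$ be the image of $P_0$ under the map
\[
a_w=\varepsilon_we^{-\tau h(w)}b_w.
\]
On the image of the shell, away from $\nabla$, the map $\kappa$ stays at a distance from $\tau Q_h$ which is bounded independently of $\tau$. Indeed, the largest convex function below $\tau h+s\delta_u+t\delta_v$, for $s,t\ge0$, lies between this function and $\tau h$, so it belongs to $\tau Q_h$.

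The closed cones $C_S$ with $S\notin\Sigma_h$ are disjoint from $Q_h$, and disjoint polyhedra are at positive distance. So for large $\tau$ the image of the shell, minus $\nabla$, lies in the set $\cN$ of $\Sigma_h$. The same holds for all subspaces near $P_0$. Since $\nabla$ is a cone, $P\setminus\nabla$ retracts onto this set. We obtain
\begin{equation}\label{eq:chain}
\pi_1(P\setminus\nabla)\longrightarrow\pi_1(\cN)\xrightarrow{\ \Psi\ }G(\Sigma_h)\xrightarrow{\ \Phi\ }\pi_1(U_\Delta),
\end{equation}
and the composition is induced by inclusion.

We claim that $\pi_1(P\setminus\nabla)$ maps onto $G(\Sigma_h)$. Before choosing $\tau$, fix for each $w$ a small linear disc in the shell, transversal to $\{b_w=0\}$ at its centre and disjoint from the other coordinate hyperplanes. Join the boundary circles to a base point by paths that avoid all coordinate hyperplanes. For large $\tau$, the paths and the circles lie in $\kappa^{-1}(O_T)$, where $T=S(h)$. So the image contains the lattice of $T$.

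Write the disc of $w$ as $b'=b_0'+b_w\xi$, where $b'$ denotes the other coordinates. Deform it by first shrinking $\xi$ to $0$ and then moving $b_0'$ to $(1,\dots,1)$ within the torus. During this deformation, $\kappa$ stays at bounded distance from the $w$-ray of $\tau h$. So the discs meet $\nabla$ only in the sheets of the walls on this ray, and in $\{b_w=0\}$ if $w$ is a corner. By section 4, these sheets are disjoint, and locally they are graphs of holomorphic functions $b_w=\phi_i(b')$ that are exponentially small in $\tau$. Hence each disc meets each sheet once and transversally. The deformation is thus an isotopy of punctured discs in $\cN$, with boundaries in $\kappa^{-1}(O_T)$.

In the final disc, follow the positive axis from the boundary inwards. It runs through the sets $H_\BB$ until it reaches $H_w$, or the centre if $w$ is a corner. Along the way we find the circle $X_{T'}^{\delta_w}$ for each triangulation $T'$ on the ray, and at the end we find $\sigma_w$. So these elements are in the image. Each flip on the ray has $w$ as a vertex. By (R1) and induction along the ray, the image contains the whole lattice of each such $T'$. The claim now follows from Lemma \ref{lem:rays}.

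The claim involves finitely many loops, so it survives a small perturbation of $P$. After such a perturbation, the composition \eqref{eq:chain} is an isomorphism by Proposition \ref{prop:zariski}. Together with the claim, this shows that $\Phi$ is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
For generic $h$, let $G_h$ be the image of $G(\Sigma_h)$ in $G_\Delta$. By Theorem \ref{thm:small}, $\Phi$ maps $G_h$ isomorphically onto $\pi_1(U_\Delta)$. Suppose that $h'=h+s\delta_u\in\cC$ is also generic, with $s>0$. The rays of $h'$ lie in $Q_h$, so $G_{h'}\subset G_h$ by Lemma \ref{lem:rays}. Both groups map isomorphically onto $\pi_1(U_\Delta)$, so they are equal.

The generic points form the complement of finitely many proper subspaces in the convex interior of $\cC$. So from $h$ we can reach every cone $C_T$ through generic points, changing one coordinate at a time. It follows that $G_h$ contains every generator, that is, $G_h=G_\Delta$.
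\end{proof}

\subsection{Smooth curves}
\begin{proof}[Proof of Theorem \ref{thm2}]
Let $V\subset\CC^A\setminus\{0\}$ be the preimage of $|L|\setminus\cD$. By Proposition \ref{prop:gkz}, $U_\Delta$ is obtained from $V$ by removing the discriminants of the long edges of $\Delta$ and the hyperplanes $\{a_w=0\}$ of the corners. These hypersurfaces are irreducible, so $\pi_1(V)$ is the quotient of $\pi_1(U_\Delta)$ by one meridian of each.

If $v$ lies in the relative interior of an edge of $\Delta$, then $\sigma_v$ is a meridian of the discriminant of that edge. Let $w$ be a corner. Since the surface is smooth, raising $h(w)$ produces a triangulation in which $w$ lies in only one triangle. For any such $T$ we have $\delta_w\in C_T$. So, starting from any point of a box of type $T$, the coefficient $a_w$ can be shrunk without meeting $\nabla$ before it vanishes. Hence $X_T^{\delta_w}$ is a meridian of $\{a_w=0\}$.

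Finally, $V\to|L|\setminus\cD$ is a $\CC^*$-bundle whose fibre is represented by $X_T^{(1,\dots,1)}$.
\end{proof}

\begin{example}
For plane conics, let $v_1,v_2,v_3$ be the midpoints of the edges of $\Delta$, and let $T$ be the triangulation containing the triangle $v_1v_2v_3$. By Lemma \ref{lem:elim}, the group is generated by the elements $x_i=X_T^{\delta_{v_i}}$. If $T'$ is the flip of $v_1v_2$, then (R2) gives $X_{T'}^{\delta_{v_1}}=X_{T'}^{\delta_{v_2}}=1$, and (R1) with $\lambda=\delta_{v_1}-\delta_{v_2}$ gives $x_1=x_2$. The only other constraints are the symmetric ones and $x_1x_2x_3=1$. We recover $\ZZ/3$, the fundamental group of the space of smooth conics.
\end{example}

\section{Questions and future directions}

\subsection{Dimer models}
L\"onne's presentation for plane curves \cite{Lo} uses only meridians, and exhibits the group as a quotient of an Artin group. Ours is closer to the Bernstein presentation of an affine braid group. Since Harnack curves are spectral curves of dimer models \cite{KO}, one may look there for a presentation of the first kind.

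\begin{question}
Fix generic coefficients on $\partial\Delta$. Does the fundamental group of the corresponding slice of $U_\Delta$ have a presentation with one generator for each face of a dimer model with polygon $\Delta$, and with relations read from its quiver?
\end{question}

\subsection{The kernel of the monodromy}
Theorem \ref{thm2} presents the source of the monodromy homomorphism, and \cite{CL,Sa1} describe its image. The presentation does not by itself identify the kernel.

\begin{question}
Is the kernel normally generated by words supported on subpolygons of bounded size?
\end{question}

\subsection{Higher dimensions}
The observation that a generic plane sees only two heights at a time is valid for any lattice polytope with a regular unimodular triangulation. What is special to polygons is the short list of local models.

\begin{question}
What are the local groups of level one and two for three-dimensional polytopes? Do they lead to a similar presentation for smooth surfaces in toric threefolds?
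\end{question}

\begin{thebibliography}{DKK16}

\bibitem[BL16]{BL} M.~Bolognesi and M.~L\"onne. Mapping class groups of trigonal loci. \emph{Selecta Math.} 22, 2016.

\bibitem[CL18]{CL} R.~Cr\'etois and L.~Lang. The vanishing cycles of curves in toric surfaces I. \emph{Compos. Math.} 154, 2018.

\bibitem[Dim92]{Di} A.~Dimca. \emph{Singularities and Topology of Hypersurfaces}. Springer, 1992.

\bibitem[DKK16]{DKK} C.~Diemer, L.~Katzarkov and G.~Kerr. Symplectomorphism group relations and degenerations of Landau--Ginzburg models. \emph{J. Eur. Math. Soc.} 18, 2016.

\bibitem[DL81]{DL} I.~Dolgachev and A.~Libgober. On the fundamental group of the complement to a discriminant variety. In \emph{Algebraic Geometry (Chicago, 1980)}, Lecture Notes in Math. 862, pages 1--25. Springer, 1981.

\bibitem[FM20]{FM} J.~Forsg{\aa}rd and L.~F. Matusevich. A Zariski theorem for monodromy of $A$-hypergeometric systems. arXiv:2005.00275.

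\bibitem[GKZ94]{GKZ} I.~M. Gelfand, M.~M. Kapranov and A.~V. Zelevinsky. \emph{Discriminants, Resultants, and Multidimensional Determinants}. Birkh\"auser, 1994.

\bibitem[HL73]{HL} H.~Hamm and L\^e D\~ung Tr\'ang. Un th\'eor\`eme de Zariski du type de Lefschetz. \emph{Ann. Sci. \'Ecole Norm. Sup.} 6, 1973.

\bibitem[HT80]{HT} A.~Hatcher and W.~Thurston. A presentation for the mapping class group of a closed orientable surface. \emph{Topology} 19, 1980.

\bibitem[Kit18]{Ki} A.~Kite. \emph{Fundamental Group Actions on Derived Categories}. PhD thesis, King's College London, 2018.

\bibitem[KO06]{KO} R.~Kenyon and A.~Okounkov. Planar dimers and Harnack curves. \emph{Duke Math. J.} 131, 2006.

\bibitem[L\"on09]{Lo} M.~L\"onne. Fundamental groups of projective discriminant complements. \emph{Duke Math. J.} 150, 2009.

\bibitem[Mik00]{Mi} G.~Mikhalkin. Real algebraic curves, the moment map and amoebas. \emph{Ann. of Math.} 151, 2000.

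\bibitem[MR01]{MR} G.~Mikhalkin and H.~Rullg{\aa}rd. Amoebas of maximal area. \emph{Int. Math. Res. Not.} 2001, no.~9.

\bibitem[MT94]{MT} B.~Moishezon and M.~Teicher. Braid group techniques in complex geometry IV. \emph{Contemp. Math.} 162, 1994.

\bibitem[Ola21]{Ol} J.~A. Olarte. The moduli space of Harnack curves in toric surfaces. \emph{Forum Math. Sigma} 9, 2021. arXiv:1706.02399.

\bibitem[Sal19]{Sa1} N.~Salter. Monodromy and vanishing cycles in toric surfaces. \emph{Invent. Math.} 216, 2019.

\bibitem[Sal26]{Sa2} N.~Salter. On the topology of some linear systems of hyperelliptic curves in Hirzebruch surfaces. arXiv:2611.14386.

\bibitem[\v{S}V22]{SV} \v{S}.~\v{S}penko and M.~Van den Bergh. On the GKZ discriminant locus. arXiv:2204.04556.

\bibitem[vdL83]{vdL} H.~van der Lek. \emph{The Homotopy Type of Complex Hyperplane Complements}. PhD thesis, Nijmegen, 1983.

\end{thebibliography}

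\end{document}
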